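\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\setenumerate[0]{label=(\alph*)}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Src}{\mathsf{Src}}
\newcommand{\Tgt}{\mathsf{Tgt}}
\newcommand{\route}{\mathsf{route}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\key}{\mathsf{key}}
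\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Conditional Lower Bound for\\ Fully Dynamic Approximate Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a $(1-\eps)$-approximate maximum matching can be maintained for a
\emph{constant} $\eps$. If edges are only deleted, or only inserted, polylogarithmic amortized
update time suffices, even in general weighted graphs. Whether this is possible when both kinds
of updates occur is a central open question on dynamic matching. The known conditional lower
bounds say nothing about constant $\eps$.

\smallskip
We give a negative answer under an average-case hypothesis on \emph{partial match}, the problem
of matching strings against patterns with wildcards. The hypothesis says that all matches
between random strings and random patterns cannot be listed in essentially linear time. It
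implies that a fully dynamic $(1-2^{-11})$-approximate matching requires amortized update time
$n^{1/(\log\log n)^{O(1)}}$. The bound holds for unweighted bipartite graphs and for randomized
algorithms that see all updates in advance. It also holds for the \emph{worst-case} update time
of incremental algorithms, and of decremental algorithms with near-linear preprocessing.

\smallskip
The hypothesis is new, and we do not derive it from a standard worst-case conjecture. We prove
it unconditionally in the list-of-points model of hashing algorithms.
\end{abstract}

\section{Introduction}

A dynamic matching algorithm maintains a large matching while the edges of an $n$-vertex graph
change. It is \emph{incremental} if edges are only inserted, \emph{decremental} if they are only
deleted, and \emph{fully dynamic} if both may happen. We are concerned with matchings whose size
is within a factor $1-\eps$ of the maximum, for a constant $\eps>0$.

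The two partially dynamic settings are well understood. Polylogarithmic or constant amortized
update time is known for incremental graphs \cite{Gup14,GLSSS19}, for decremental bipartite
graphs \cite{BGS20}, and for decremental general graphs \cite{ABD22}. Dudeja \cite{Dud23} and
Chen, Sidford and Tu \cite{CST23} extended the decremental result to general \emph{weighted}
graphs; see \cite{BC25,Che26} for later work. All these bounds are amortized, and \cite{CST23}
leave de-amortization as an open problem.

The fully dynamic setting looks very different. Gupta and Peng \cite{GP13} achieve update time
$O(\sqrt m/\eps^2)$. Liu \cite{Liu24} achieves $n/2^{\Omega(\sqrt{\log n})}$, and $O(n^{0.58})$
when the updates are known in advance. Behnezhad and Ghafari \cite{BG24} and Assadi, Khanna and
Kiss \cite{AKK25} bound the update time in terms of the density of ordered
Ruzsa--Szemer\'edi graphs. This density is at least $n^{\Omega(1/\log\log n)}$ \cite{FLN02}, which
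limits those algorithms but is not a lower bound for the problem.

Lower bounds have been hard to come by. Those for exact matching \cite{HKNS15,Dah16} yield only
bounds that are polynomial in $1/\eps$. Liu \cite{Liu24} rules out update time
$\poly(1/\eps)\cdot n^{1-\Omega(1)}$ under a conjecture on approximate online matrix-vector
multiplication, and shows that the two problems are essentially equivalent. That result also
needs $\eps$ to shrink with $n$. Bernstein and Chen \cite{BC25} reduce the fully dynamic problem
to worst-case partially dynamic ones. For constant $\eps$, we know of no earlier reduction that
rules out polylogarithmic update time from the hardness of an unrelated problem. We give such a
reduction, starting from the partial match problem \cite{Riv76}.

\begin{definition}\label{def:pm}
Let $d$ be even and let $\Sigma$ be an alphabet of size $q$. A \emph{point} is a string in
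$\Sigma^d$. A \emph{pattern} is a string in $(\Sigma\cup\{*\})^d$ with exactly $d/2$ stars. A
point \emph{matches} a pattern if they agree outside the stars. An instance $(E,Q)$ of
$\D(d,q,p)$ is drawn by putting each point in $E$ with probability $p$ and each pattern in $Q$
with probability $1/\binom{d}{d/2}$, all independently. An \emph{incidence} is a pair
$(e,\pi)\in E\times Q$ such that $e$ matches $\pi$.
\end{definition}

Let $p=q^{-s}$ with $s\le d/4$, and let $N=q^{d-s}$. In expectation there are $N$ points,
$q^{d/2}\le N$ patterns and $N$ incidences. So both the input and the output have about $N$
items. Sorting finds all incidences in time $N\cdot2^{O(s)}\cdot\poly(d\log q)$
(Observation~\ref{obs:upper}). We assume that the factor $2^{O(s)}$ cannot be essentially
eliminated. Any constant in the exponent is good enough.

\begin{hypothesis}[Random Partial Match]\label{hyp:pm}
Fix a polynomial-time computable sequence of triples $(d,q,s)$ in which $d$ is even and tends to
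infinity, $d/(\log d)^{O(1)}\le s\le d/4$, and $d\le q\le 2^{(\log d)^{O(1)}}$. No randomized
algorithm lists all incidences of an instance of $\D(d,q,q^{-s})$ with probability at least
$2/3$ in expected time $q^{d-s}\cdot 2^{o(s)}$.
\end{hypothesis}

\begin{theorem}\label{thm:main}
Let $\eps_0=2^{-11}$ and let $\tau(n)=2^{o(\log n/(\log\log n)^9)}$. Under
Hypothesis~\ref{hyp:pm}, none of the following exists for $(1-\eps_0)$-approximate maximum
matching in unweighted bipartite graphs.
\begin{enumerate}
\item A fully dynamic algorithm with amortized update time $\tau(n)$, even one that is given the
whole update sequence in advance.
\item An incremental algorithm with worst-case update time $\tau(n)$.
\item A decremental algorithm with worst-case update time $\tau(n)$ and preprocessing time
$O((m+n)\tau(n))$.
\end{enumerate}
This includes randomized algorithms that achieve the approximation only in expectation and only
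against an oblivious adversary.
\end{theorem}

Thus, under the hypothesis, the polylogarithmic bounds of \cite{BGS20,ABD22,Dud23,CST23} can
neither be extended to the fully dynamic setting nor be de-amortized at polylogarithmic cost.
The reduction itself is unconditional: any algorithm in Theorem~\ref{thm:main} gives the partial
match algorithm that the hypothesis forbids. Our second result shows that this algorithm could
not be a hashing scheme in the list-of-points model of \cite{ALRW17}, which we recall in
Section~\ref{sec:evidence}.

\begin{theorem}\label{thm:evidence}
Let $q\ge d$ and $4\le s\le d/4$. Every list-of-points scheme has expected cost
$\Omega(q^{d-s}\cdot2^{s/12})$ on $\D(d,q,q^{-s})$.
\end{theorem}

We should be clear about what is not proved. Hypothesis~\ref{hyp:pm} is introduced here.
Partial match is a form of the orthogonal vectors problem (see \cite{AWY15}), but we do not know
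how to derive this average-case statement from SETH or the OMv conjecture.
Theorem~\ref{thm:evidence} does not cover algebraic algorithms, which recently refuted the 3SUM
and APSP hypotheses \cite{AV26}. Finally, our bound is slightly less than polynomial, and it does
not apply to algorithms that only estimate the \emph{size} of the matching.

\subsection{Our Techniques}

With $O(n)$ updates, a dynamic algorithm can be made to find a nearly maximum matching in any
induced subgraph $H[A,B]$ of a bipartite graph $H$. For constant $\eps$, this is informative only
if $H[A,B]$ has a matching of linear size. It saves time only if $H[A,B]$ is much sparser than
$H$. So $H$ must resemble a Ruzsa--Szemer\'edi graph \cite{RS78}. Three obstacles remain.

\begin{enumerate}
\item \label{obs:a} The standard Ruzsa--Szemer\'edi graphs are easy. In \cite{FLN02,GKK12}, an edge
joins $x$ to $x+u$, and an induced matching consists of edges with one \emph{label} $u$. A hash
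table indexed by labels finds it at once.
\item \label{obs:b} Those graphs only separate labels that are far apart in Hamming distance. We
will need to detect a difference in a single position. Doing this directly keeps a
$1/\poly(\log n)$ fraction of the vertices, so $\eps$ would not be constant.
\item \label{obs:c} An approximation algorithm may overlook any particular edge, while we have to
list every incidence.
\end{enumerate}

For \ref{obs:a}, we apply two tests in sequence. The first checks that $u$ equals a string $y$
outside a set $S$ of coordinates. If an edge passes, then its two endpoints determine the same
string, namely $x$ outside $S$. We call this string the \emph{key}. The second test compares a
short \emph{tag} on the edge with an \emph{arbitrary function} of the key. In this way, one
induced subgraph answers a separate partial match query for every key. A table indexed by keys
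no longer helps, since the meaning of a key changes with $S$.

For \ref{obs:b}, we split the exact test into $r=O(\log\log n)$ tests, one for each bit of the
Hamming distance. Each keeps a constant fraction of the vertices, so their conjunction would
keep only a $2^{-\Theta(r)}$ fraction. We instead combine them along a binary tree. At each node
we take $16$ copies of the conjunction of the two children, and an edge modifies just one copy.
This restores constant density. It multiplies the length of a vertex name by only $\poly(r)$ in
total. The bits of a vertex name that an edge leaves alone become part of the key, so the extra
vertices do useful work.

For \ref{obs:c}, we mix a small random part of the input into a fresh random instance. The
matching algorithm then cannot consistently miss the same incidence.

Several ingredients are borrowed. Testing a label by a linear form of counters comes from
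\cite{FLN02}. Changing one of several coordinates generalizes the induced matchings of the
hypercube. The step for \ref{obs:c} follows the sampler arguments of \cite{IJKW10,HS23}.

\paragraph{Notation} Logarithms are to base $2$, and $\mu(G)$ is the size of a maximum matching
of $G$. We work on a word RAM with logarithmic word size. A dynamic algorithm can be asked to
\emph{report} a matching of the current graph $G$. It is $(1-\eps)$-approximate if, for every
fixed sequence of operations, each report has expected size at least $(1-\eps)\mu(G)$. It has
amortized update time $\tau(n)\ge 1$ if, starting from the empty graph, $U$ updates and $J\ge1$
reports take expected time $O(\tau(n)(U+nJ))$. It has worst-case update time $\tau(n)$ if each
update takes expected time $O(\tau(n))$ and each report takes expected time $O(n\tau(n))$. We
write $\KL$ for relative entropy, in nats.

\subsection*{Some Tools from the Literature}

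We use three standard facts, whose short proofs are in Appendix~\ref{app:missing}. The first
combines the connection to induced subgraphs \cite{Liu24,BG24} with the rollback technique
\cite{AV14}. It is our only use of the dynamic algorithm.

\begin{lemma}\label{lem:induced}
Suppose one of the three algorithms in Theorem~\ref{thm:main} exists. Let $H$ be a bipartite
graph with $n_0$ vertices on each side, and let $(A_1,B_1),\dots,(A_J,B_J)$ be pairs of left and
right vertex sets. In expected time $O(\tau(4n_0)(|E(H)|+n_0J))$, one can compute matchings $M_j$
of $H[A_j,B_j]$ with
\[
\E|M_j|\ge\mu(H[A_j,B_j])-2\eps_0n_0 .
\]
\end{lemma}

The second is a form of Shearer's inequality. The third is a Gilbert--Varshamov bound.

\begin{lemma}\label{lem:shearer}
Let $\xi$ be a product distribution of full support on a finite product set, and let $\zeta$ be
any distribution on this set. Draw a sample from $\zeta$, keep each coordinate independently
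with probability $\rho$, and redraw the others from $\xi$. The resulting distribution
$\zeta^\rho$ satisfies $\KL(\zeta^\rho\|\xi)\le\rho\cdot\KL(\zeta\|\xi)$.
\end{lemma}

\begin{lemma}\label{lem:code}
For $g\ge1$, one can compute in time $2^{O(g)}$ vectors $c_a\in\{\pm1\}^{16g}$, one for each
$a\in\{0,1\}^g$, such that $|\ip{c_a}{c_{a'}}|\le 8g$ whenever $a\ne a'$.
\end{lemma}

\subsection*{Main Result}

Theorem~\ref{thm:main} follows from two lemmas. The first, which is the core of the paper, uses
the matching algorithm to find a noticeable fraction of the incidences.

\begin{lemma}\label{lem:partial}
Suppose one of the three algorithms in Theorem~\ref{thm:main} exists. For every large even $b$,
one can compute in time $\poly(b)$ parameters $d,q,s,n,p_0,\sigma$ with the following properties.
\begin{enumerate}
\item \label{item:params} The number $d$ is even, $q$ and $p_0$ are powers of two,
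$q^{-d/2}\le p_0\le q^{-s}$, and
\[
d=\Theta(b\log^4b),\quad \log q=\Theta(\log^3b),\quad s=\Theta(b/\log^2b),\quad
\log n=\Theta(b\log^7b),\quad \sigma=2^{-o(s)} .
\]
\item \label{item:alg} Let $N_0=p_0q^d$. On an instance of $\D(d,q,p_0)$, an algorithm
\textsc{Partial-List} runs in expected time $N_0\cdot\tau(n)\cdot\poly(d)$, outputs only
incidences, and outputs at least $\sigma N_0$ distinct incidences in expectation.
\end{enumerate}
\end{lemma}

The second turns any such algorithm into one that finds everything.

\begin{lemma}\label{lem:correct}
Let $q\ge2$ and $p\ge q^{-d/2}$. Suppose that on $\D(d,q,p)$ some algorithm runs in expected time
$\mathcal T\ge pq^d$, outputs only incidences, and outputs at least $\sigma pq^d$ distinct
incidences in expectation. Then all incidences can be listed with probability at least
$1-q^{-2d}$ in expected time $\mathcal T\cdot\sigma^{-5}\cdot\poly(d\log q)$.
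\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose one of the algorithms exists, and take the parameters of Lemma~\ref{lem:partial}. As $b$
grows, the triples $(d,q,s)$ lie in the range of Hypothesis~\ref{hyp:pm}. Let $(E,Q)$ be an
instance of $\D(d,q,q^{-s})$. Assign each point of $E$ to one of $q^{-s}/p_0$ parts,
independently and uniformly. Each part, together with $Q$, is distributed as $\D(d,q,p_0)$. We
solve it by applying Lemma~\ref{lem:correct} to \textsc{Partial-List}.

There are at most $q^{d/2}$ parts, so we find all incidences with probability $1-o(1)$. The
expected time is $q^{d-s}\cdot\tau(n)\cdot\sigma^{-5}\cdot\poly(d)$. Since
$\log n/(\log\log n)^9=\Theta(b/\log^2b)=\Theta(s)$, this is $q^{d-s}\cdot2^{o(s)}$, which
contradicts the hypothesis.
\end{proof}

\section{Algorithm for Lemma~\ref{lem:partial}}\label{sec:partial}

Given a large even $b$, set $\ell=200\lceil\log b\rceil$ and $L=\ell b$. Let $r$ be the least
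power of two with $2^r>L$, and let $P=2^r$. Then $r=\Theta(\log b)$ and $P\le L^2$. We view $L$
positions as $b$ groups of $\ell$ positions each.

\begin{definition}
A \emph{label} is a vector $u\in\{0,1\}^L$. A \emph{filter} is a pair $\varphi=(S,y)$, where $S$
is a set of $b/2$ groups and $y$ assigns a bit to each position outside $S$. A label
\emph{agrees} with $\varphi$ if it equals $y$ outside $S$. Exactly $K=2^{L/2}$ labels agree with
each filter, and there are $J=\binom{b}{b/2}K$ filters.
\end{definition}

The vertices of our graphs will be states of the following gadget.

\begin{definition}
There are $r^5$ \emph{cells}. Each holds a \emph{register} in $\Z_P^L$ and a \emph{flag} in
$\{0,1\}$. A \emph{state} specifies the contents of all cells, and $V$ is the set of states. A
\emph{route} is a set of $r$ cells, listed in a fixed order. If all flags of a state $v$ on a
route $R$ are $0$, then $\move(v,R,u)$ is the state obtained by adding $u$ to every register on
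$R$ and setting these flags to $1$. Otherwise the move is undefined.
\end{definition}

\begin{lemma}\label{lem:gadget}
There is a family $\mathcal R$ of $16^{r-1}$ routes with the following property. For every
filter $\varphi$, there are disjoint sets $\Src,\Tgt\subseteq V$ and a map
$\route\colon\Src\cup\Tgt\to\mathcal R$, all of which can be evaluated in time $\poly(b)$, such
that:
\begin{enumerate}
\item \label{item:dense} $|\Src|\ge|V|/8$.
\item \label{item:sound} If $v\in\Src$, $R\in\mathcal R$ and $v'=\move(v,R,u)\in\Tgt$, then $u$
agrees with $\varphi$ and $R=\route(v)=\route(v')$.
\item \label{item:complete} If $v\in\Src$ and $u$ agrees with $\varphi$, then
$\move(v,\route(v),u)$ is defined and lies in $\Tgt$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:gadget}. From now on, routes are members of $\mathcal R$.

\subsection{Parameters}

Set
\[
q=2^{\ell(r^2+1)},\qquad d=2r^4b,\qquad s=\Bigl\lfloor\frac{b}{4(r^2+1)}\Bigr\rfloor,\qquad
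t=\Bigl\lceil\frac{3b}{\log q}\Bigr\rceil .
\]
Note that $q^s\le2^{L/4}$ and $t=O(b/\log^3b)$. We call the first $b$ coordinates of a string the
\emph{block}, and the next $t$ coordinates the \emph{tag coordinates}. A pattern is \emph{usable}
if it has exactly $b/2$ stars in the block and none in the tag coordinates. Let
\[
\nu=\binom{d-b-t}{(d-b)/2}\Big/\binom{d}{d/2},\qquad g=\lceil\log(1/\nu)\rceil,\qquad T=2^g .
\]

\begin{observation}\label{obs:nu}
We have $2^{-b}3^{-t}\le\nu\le1/\binom{b}{b/2}$. Hence $1\le g\le3b$ and
$\binom{b}{b/2}\le 1/\nu\le T<2^{b+1}3^t$.
\end{observation}
\begin{proof}
The number $\nu$ is the probability that a random set of $d/2$ coordinates meets the first $b+t$
coordinates in exactly a given half of the block. These events are disjoint for different
halves, which gives the upper bound. For the lower bound, let $d'=d-b$. Since $\binom{2j}{j}/4^j$
decreases with $j$, we have $\binom{d'}{d'/2}\ge2^{-b}\binom{d}{d/2}$. Since $t\le d'/4$, we also
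have
\[
\binom{d'-t}{d'/2}\Big/\binom{d'}{d'/2}=\prod_{j=0}^{t-1}\frac{d'/2-j}{d'-j}\ge3^{-t}.\qedhere
\]
\end{proof}

Let $Z=\Z_{32g}^{16g}$, $n_0=|V|\cdot|Z|$ and $n=4n_0$. Let $p_0$ be the power of two for which
\[
\theta:=p_0K/|Z|\in(1/8,1/4] .
\]
For large $b$ we have $\log|Z|\le48b\log(96b)\le L/4$. Since $K\le q^{b/2}$, it follows that
\begin{equation}\label{eq:p0}
q^{-d/2}\le q^{-b/2}/8\le p_0\le2^{-L/4}\le q^{-s}.
\end{equation}
Moreover, $\log n=2+r^5(Lr+1)+\log|Z|=\Theta(b\log^7b)$. This proves
Lemma~\ref{lem:partial}\ref{item:params}, except for the bound on $\sigma$.

\subsection{Turning Points into Edges}

Identify $\Sigma$ with $(\Z_P^\ell)^r\times\{0,1\}^\ell$, and identify the $i$-th coordinate of
the block with the $i$-th group of positions. The block of a point then consists of $r$
registers $x_1,\dots,x_r\in\Z_P^L$ and a label $u$. Read the other $d-b$ symbols as a bit string.
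Its first $g$ bits are the \emph{tag} of the point. They lie in the tag coordinates, because
$g\le t\log q$. The remaining bits are the \emph{address}.

A \emph{context} is a route together with the contents of all cells outside that route. The
number of contexts is
\[
W=16^{r-1}\cdot(2P^L)^{r^5-r},
\]
which is a power of two. The address has at least $(2r^4-1)Lr^2-3b$ bits, and for large $b$ this
exceeds $r^6L+r^5+4r\ge\log W$. So we may identify addresses with pairs consisting of a context
and an \emph{index}. We build one bipartite graph $H$ for each index. Fix the index from now on.

Both sides of $H$ are copies of $V\times Z$. Consider a point of $E$ with this index, and let $R$
be the route of its context, $u$ its label and $a$ its tag. Let $v$ be the state that has the
registers $x_1,\dots,x_r$ and zero flags on $R$, and that follows the context elsewhere. We
choose $z\in Z$ uniformly and independently, and we add the edge
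\[
(v,z)\ \longrightarrow\ \bigl(\move(v,R,u),\,z+c_a\bigr),
\]
where $c_a$ is given by Lemma~\ref{lem:code}.

An edge determines its point, because the flags that change reveal $R$ and the differences
reveal $u$ and $a$. A \emph{potential edge} is an edge that arises in this way from some point of
$\Sigma^d$ and some $z$. Each potential edge is present with probability $p_0/|Z|=\theta/K$.
Potential edges of different points are present independently of each other and of $Q$.

\subsection{Turning Patterns into Induced Subgraphs}

Fix a filter $\varphi=(S,y)$. A \emph{key} is a context together with the values of $r$ registers
at the positions outside $S$. For $v\in\Src$, let $\key(v)$ consist of $\route(v)$, the contents
of the cells outside this route, and the registers on this route restricted to the positions
outside $S$. For $v'\in\Tgt$, define $\key(v')$ in the same way, but subtract $y$ from each of
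the restricted registers.

The index, the filter, a key $\kappa$ and a tag $a$ together specify all coordinates of a point
except the block coordinates in $S$. We say that a usable pattern \emph{covers} $(\kappa,a)$ if
its stars in the block are exactly $S$ and it agrees with this partial point outside its stars.
Exactly $\nu\binom{d}{d/2}$ patterns cover $(\kappa,a)$. For a fixed key, different tags are
covered by different patterns.

Let $F(\kappa)$ be the first tag $a$ for which some pattern of $Q$ covers $(\kappa,a)$, and let
$\pi(\kappa)$ be one such pattern. If there is no such tag, let $F(\kappa)=\bot$. By
Observation~\ref{obs:nu},
\begin{equation}\label{eq:F}
\Pr[F(\kappa)=\bot]\le \exp(-T\nu)<1/2 .
\end{equation}
Let $I=\{0,\dots,8g-1\}\subseteq\Z_{32g}$. We define a set of left vertices and a set of right
vertices by
\begin{align*}
A_\varphi&=\bigl\{(v,z): v\in\Src,\ a:=F(\key(v))\ne\bot,\ \ip{c_a}{z}\in I\bigr\},\\
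B_\varphi&=\bigl\{(v',z'): v'\in\Tgt,\ a:=F(\key(v'))\ne\bot,\ \ip{c_a}{z'}-16g\in I\bigr\}.
\end{align*}

\begin{claim}\label{claim:edges}
Let $(v,z)\in A_\varphi$. A potential edge at $(v,z)$ ends in $B_\varphi$ if and only if its route
is $\route(v)$, its label agrees with $\varphi$, and its tag is $F(\key(v))$. In that case its
other endpoint $(v',z')$ satisfies $\key(v')=\key(v)$, and its point matches $\pi(\key(v))$.
\end{claim}
\begin{proof}
Let the edge have route $R$, label $u$, tag $a'$ and other endpoint $(v',z')$. By
Lemma~\ref{lem:gadget}\ref{item:sound} and \ref{item:complete}, we have $v'\in\Tgt$ if and only if
$R=\route(v)$ and $u$ agrees with $\varphi$. Suppose this holds. Then $\route(v')=R$, the cells
outside $R$ are unchanged, and outside $S$ each register on $R$ has increased by $y$. Hence
$\key(v')=\key(v)$, and both endpoints use the same tag $a=F(\key(v))$. Now
\[
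\bigl(\ip{c_a}{z'}-16g\bigr)-\ip{c_a}{z}\equiv\ip{c_a}{c_{a'}}-16g\pmod{32g}.
\]
If $a'=a$, this difference is $0$, so $(v',z')\in B_\varphi$. If $a'\ne a$, it lies in
$[8g,24g]$ modulo $32g$. No two elements of $I$ have such a difference, so
$(v',z')\notin B_\varphi$. Finally, when $a'=a$, the point extends the partial point specified by
$\key(v)$ and $a$. It therefore matches every pattern that covers this pair.
\end{proof}

Call an edge of $H[A_\varphi,B_\varphi]$ \emph{isolated} if it shares no endpoint with another
edge of that subgraph.

\begin{claim}\label{claim:isolated}
The expected number of isolated edges in $H[A_\varphi,B_\varphi]$ is at least $3n_0/2048$.
\end{claim}
\begin{proof}
For each tag $a$, exactly a quarter of all $z\in Z$ satisfy $\ip{c_a}{z}\in I$. By
Lemma~\ref{lem:gadget}\ref{item:dense} and \eqref{eq:F}, we get $\E|A_\varphi|\ge n_0/64$.

Now condition on $Q$, which fixes $A_\varphi$ and $B_\varphi$. By Claim~\ref{claim:edges}, each
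vertex of $A_\varphi$ has exactly $K$ potential edges into $B_\varphi$, one for each agreeing
label. A vertex of $B_\varphi$ determines the route and the tag of all its potential edges from
$A_\varphi$. So it has at most $K$ of them, again with distinct labels. Potential edges with
distinct labels come from distinct points. Thus each potential edge between $A_\varphi$ and
$B_\varphi$ is present and isolated with probability at least $(\theta/K)(1-2\theta)$. The
expected number of isolated edges is therefore at least
$\theta(1-2\theta)|A_\varphi|\ge\frac3{32}|A_\varphi|$.
\end{proof}

\subsection{The Algorithm \textsc{Partial-List}}

\begin{algorithm}[H]
\caption{\textsc{Partial-List}$(E,Q)$}
\begin{algorithmic}[1]
\State Compute the vectors $c_a$, and tabulate $F$ and $\pi$ for all indices and filters.
\For{each index}
  \State Build $H$, and build $(A_\varphi,B_\varphi)$ for all $J$ filters $\varphi$.
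  \State Use Lemma~\ref{lem:induced} to find a matching $M_\varphi$ of $H[A_\varphi,B_\varphi]$
  for every $\varphi$.
  \For{each filter $\varphi$ and each edge of $M_\varphi$, with left endpoint $(v,z)$}
    \State Output the point of this edge together with the pattern $\pi(\key(v))$.
  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
By Claim~\ref{claim:edges}, every output is an incidence. The outputs are distinct, since the
point determines the index and the edge, and the pattern determines the filter.

A matching of $H[A_\varphi,B_\varphi]$ that omits $j$ isolated edges can be enlarged by $j$. So
by Lemma~\ref{lem:induced}, the matching $M_\varphi$ omits at most $2\eps_0n_0=2n_0/2048$ isolated
edges in expectation. With Claim~\ref{claim:isolated}, this gives $\E|M_\varphi|\ge n_0/2048$.

We compare this with the expected number $m_H$ of edges of $H$. We have $q^b=P^{Lr}K^2$ and
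$|V|=(2P^L)^{r^5}$, so $Wq^b=|V|K^2P^3/16$. Hence
\[
m_H=p_0\cdot Wq^b\cdot T=\frac{\theta\,n_0KTP^3}{16}
\qquad\text{and}\qquad
\frac{Jn_0}{m_H}=\frac{16\binom{b}{b/2}}{\theta\,TP^3}.
\]
By Observation~\ref{obs:nu} and $\binom{b}{b/2}\ge2^b/(b+1)$,
\begin{equation}\label{eq:ratio}
\frac{32}{(b+1)3^tP^3}\le\frac{Jn_0}{m_H}\le128 .
\end{equation}
The sum of $m_H$ over all indices is $N_0$. So the expected number of outputs is at least
$\sigma N_0$, where
\[
\sigma=\frac1{64(b+1)3^tP^3}.
\]
As $t=O(b/\log^3b)$ and $s=\Theta(b/\log^2b)$, we have $\sigma=2^{-o(s)}$.

\paragraph{Runtime} The vectors $c_a$ take time $2^{O(b)}\le N_0$. To tabulate $F$ and $\pi$, we
take each usable pattern of $Q$, fill in its stars outside the block in all $q^{(d-b)/2}$ ways,
and sort the results. The expected number of results is at most $q^{d-b/2}$, which is at most
$8N_0$ by \eqref{eq:p0}. For one index, building the graph and the sets takes expected time
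$(m_H+Jn_0)\poly(d)$. Lemma~\ref{lem:induced} takes expected time $O(\tau(n)(m_H+Jn_0))$. By
\eqref{eq:ratio} we have $Jn_0=O(m_H)$, so the total is $N_0\cdot\tau(n)\cdot\poly(d)$.
\end{proof}

\section{Building Blocks for \textsc{Partial-List}}\label{sec:gadget}

We now prove Lemma~\ref{lem:gadget}. The cells and routes defined below do not depend on the
filter. To define sources and targets, fix a filter $\varphi=(S,y)$.

\subsection{Testing One Bit of the Distance}

Let $|y|$ be the number of ones in $y$. For a register $x$, let
\[
f(x)=\sum_{i\text{ outside }S}(1-2y_i)\,x_i\bmod P .
\]
Let $\delta(u)$ be the number of positions outside $S$ at which $u$ differs from $y$. For bits
$u_i$ and $y_i$ we have $(1-2y_i)u_i+y_i=|u_i-y_i|$. Therefore
\begin{equation}\label{eq:dist}
f(x+u)+|y|\equiv f(x)+\delta(u)\pmod P,\qquad 0\le\delta(u)<P .
\end{equation}

Each cell will have a \emph{type} $j\in\{0,\dots,r-1\}$. Number the bits of a residue modulo $P$
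from the least significant one, starting at $0$. A cell of type $j$ with register $x$ is a
\emph{source} if its flag is $0$ and bit $j$ of $f(x)$ is $0$. It is a \emph{target} if its flag
is $1$ and bit $j$ of $f(x)+|y|$ is $0$. These events are disjoint. Since $f$ maps a uniform
register to a uniform residue, each event holds for exactly a quarter of the contents.

\begin{observation}\label{obs:cell}
Consider adding $u$ to the register of a source cell and setting its flag to $1$. If $u$ agrees
with $\varphi$, the result is a target, whatever the type. If $u$ does not agree with $\varphi$,
there is a type $j$, depending only on $u$ and $\varphi$, for which the result is never a target.
\end{observation}
\begin{proof}
The first statement is \eqref{eq:dist} with $\delta(u)=0$. For the second, let $j$ be the position
of the lowest nonzero bit of $\delta(u)$. Adding $\delta(u)$ to any residue flips its bit $j$.
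\end{proof}

\subsection{Combining the Tests at Constant Density}

For each dyadic interval of $2^i$ types, we define a \emph{gadget of level $i$}. A gadget of level
$0$ is a single cell of the given type, and its only route is that cell.

A gadget of level $i\ge1$ has $16$ \emph{slots}. Each slot holds two gadgets of level $i-1$, one
for each half of the interval. A route is formed by choosing one slot and one route in each of
its two gadgets. By induction, a gadget of level $i$ has $32^i$ cells and $16^{2^i-1}$ routes, and
each route contains exactly one cell of each type in the interval.

A slot is a source if both of its gadgets are sources, and it is a target if both are targets.
The gadget is a \emph{source} if exactly one slot is a source and no slot is a target. It is a
\emph{target} if exactly one slot is a target and no slot is a source. By induction, no slot or
gadget is both. The \emph{canonical route} of a source or a target chooses this unique slot and
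continues with the canonical routes of its two gadgets.

\begin{claim}\label{claim:density}
In a gadget of level $i$, sources and targets each form the same fraction
$\alpha_i\in[1/8,1/4]$ of the states.
\end{claim}
\begin{proof}
We have $\alpha_0=1/4$. In a uniform state of level $i\ge1$, the slots are independent. Each is a
source with probability $\beta=\alpha_{i-1}^2\in[1/64,1/16]$ and a target with the same
probability. Hence $\alpha_i=16\beta(1-2\beta)^{15}$. This function increases up to $\beta=1/32$
and then decreases. At $\beta=1/64$, $1/32$ and $1/16$, its values are
\[
\tfrac14(31/32)^{15}>0.15,\qquad \tfrac12(15/16)^{15}<0.2,\qquad (7/8)^{15}>0.13 .\qedhere
\]
\end{proof}

\begin{claim}\label{claim:route}
Let $v$ be a source state of a gadget of any level.
\begin{enumerate}
\item Suppose $v'=\move(v,R,u)$ is a target. Then $R$ is the canonical route of both $v$ and $v'$,
and every cell of $R$ is a source in $v$ and a target in $v'$.
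\item If $u$ agrees with $\varphi$, then the move along the canonical route of $v$ is defined and
leads to a target.
\end{enumerate}
\end{claim}
\begin{proof}
We use induction on the level. At level $0$, the first part is immediate and the second is
Observation~\ref{obs:cell}.

For the first part at a higher level, consider a slot that $R$ does not use. It has the same
contents in $v$ and $v'$. It is not a source, because $v'$ has no source slot. It is not a target,
because $v$ has no target slot. Thus the slot used by $R$ is the unique source slot of $v$ and the
unique target slot of $v'$. Apply the induction hypothesis to its two gadgets.

For the second part, the induction hypothesis turns the unique source slot into a target slot.
The other slots are unchanged, and none of them is a source or a target.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Take the gadget of level $\log r$. It has $r^5$ cells and $16^{r-1}$ routes. Let $\Src$ and $\Tgt$
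be its sources and targets, and let $\route$ give the canonical route. All of these can be
evaluated from the definition in time $\poly(b)$. Part~\ref{item:dense} is
Claim~\ref{claim:density}, and part~\ref{item:complete} is the second part of
Claim~\ref{claim:route}. For part~\ref{item:sound}, the first part of Claim~\ref{claim:route}
identifies the route. It also shows that a cell of every type goes from a source to a target. By
Observation~\ref{obs:cell}, the label $u$ agrees with $\varphi$.
\end{proof}

\section{Proof of Lemma~\ref{lem:correct}}

We first make the given algorithm symmetric. Permute the coordinates at random, apply an
independent random cyclic shift of the alphabet in each coordinate, run the algorithm, and map
its output back. These transformations preserve $\D(d,q,p)$. They also act transitively on the
pairs $(e,\pi)$ in which the point $e$ matches the pattern $\pi$. So the symmetrized algorithm
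$\mathcal A$ outputs every such pair with the same probability. The expected number of incidences
is $pq^d$, and therefore
\begin{equation}\label{eq:sym}
\Pr[\mathcal A\text{ outputs }(e,\pi)\mid e\in E,\ \pi\in Q]\ge\sigma .
\end{equation}

View an instance as a vector of independent bits, one for each point and one for each pattern.
Let $\Lambda=5d\ln q$ and $\rho=\sigma^2/\Lambda$. A \emph{trial} keeps each bit of the input
independently with probability $\rho$, redraws the other bits from their distributions, and runs
$\mathcal A$ on the result. It returns those outputs that are incidences of the original input.
We perform $\lceil4\Lambda^3/\sigma^5\rceil$ independent trials on the same input.

To implement a trial, draw a fresh instance and toss the $\rho$-coin only for the points and
patterns that occur in the input or in the fresh instance. The instance passed to $\mathcal A$ is
distributed as $\D(d,q,p)$. Since $q^{d/2}\le pq^d\le\mathcal T$, one trial takes expected time
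$\mathcal T\poly(d\log q)$. This proves the time bound.

Now fix a point $e$ and a pattern $\pi$ that it matches, and condition on both being in the input.
Let $\omega$ be the vector of all other bits, and let $\xi$ be its distribution. Let $w(\omega)$
be the probability that a trial returns $(e,\pi)$, given $\omega$ and given that the bits of $e$
and $\pi$ are both kept.

\begin{claim}\label{claim:bad}
$\Pr_{\omega\sim\xi}[w(\omega)<\sigma/4]\le\exp(-\Lambda)$.
\end{claim}
\begin{proof}
Let $\beta>0$ be the probability of this event, and let $\zeta$ be $\xi$ conditioned on it. Then
$\KL(\zeta\|\xi)=\ln(1/\beta)$. Run $\mathcal A$ on an instance that contains $e$ and $\pi$. If the
other bits are drawn from $\xi$, it outputs $(e,\pi)$ with probability at least $\sigma$, by
\eqref{eq:sym}. If they are drawn from $\zeta^\rho$, this probability is
$\E_\zeta[w]<\sigma/4$. So $\xi$ and $\zeta^\rho$ have total variation distance at least
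$3\sigma/4$. Pinsker's inequality and Lemma~\ref{lem:shearer} give
\[
2(3\sigma/4)^2\le\KL(\zeta^\rho\|\xi)\le\rho\ln(1/\beta).
\]
Hence $\ln(1/\beta)\ge\sigma^2/\rho=\Lambda$.
\end{proof}

If $w(\omega)\ge\sigma/4$, each trial returns $(e,\pi)$ with probability at least
$\rho^2\sigma/4=\sigma^5/(4\Lambda^2)$. All trials then miss it with probability at most
$\exp(-\Lambda)$. There are at most $(2q)^d$ pairs $(e,\pi)$ to consider. By
Claim~\ref{claim:bad} and a union bound, we miss some incidence with probability at most
$2(2q)^dq^{-5d}\le q^{-2d}$. \qed

\section{Evidence for Hypothesis~\ref{hyp:pm}}\label{sec:evidence}

Throughout this section, $s\le d/4$, $p=q^{-s}$ and $N=pq^d$. We start with the upper bound that
the hypothesis refers to.

\begin{observation}\label{obs:upper}
All incidences of $\D(d,q,p)$ can be listed with probability at least $2/3$ in expected time
$N\cdot3^s\cdot\poly(d\log q)$.
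\end{observation}
\begin{proof}
Pick a random set $Y$ of $s$ coordinates. A given pattern has stars on all of $Y$ with probability
$\prod_{j<s}\frac{d/2-j}{d-j}\ge3^{-s}$. For each such pattern, fill in its other stars in all
$q^{d/2-s}$ ways. This produces at most $N$ strings in expectation. Sort them together with the
points, by the coordinates outside $Y$, to find all incidences of these patterns. Repeat
$O(3^sd\log q)$ times.
\end{proof}

This algorithm places points in buckets and lets each pattern inspect some of them. The
list-of-points model \cite{ALRW17} allows arbitrary buckets and charges nothing for finding them.
It was used for partial match and related problems in \cite{AK20}. Below, we identify a pattern
with the set of points that match it.

\begin{definition}
A \emph{list-of-points scheme} consists of a family $\mathcal B$ of subsets of $\Sigma^d$ and, for
each pattern $\pi$, a subfamily $\mathcal B(\pi)$ whose union contains $\pi$. Both are fixed before
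the instance is drawn. Its cost on $(E,Q)$ is
\[
\sum_{B\in\mathcal B}|E\cap B|\;+\;\sum_{\pi\in Q}\sum_{B\in\mathcal B(\pi)}\bigl(1+|E\cap B|\bigr).
\]
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:evidence}]
Let $\Gamma=\binom{d}{d/2}$, $h=\lfloor s/4\rfloor$ and $\lambda=2^{h/3}$. The expected cost is
\[
p\sum_{B\in\mathcal B}|B|\;+\;\frac1\Gamma\sum_\pi\sum_{B\in\mathcal B(\pi)}(1+p|B|).
\]
Give each pair $(\pi,B)$ with $B\in\mathcal B(\pi)$ the weight $|B\cap\pi|$. Every point matches
$\Gamma$ patterns, so the total weight is at least $\Gamma q^d$. Call a pair \emph{tight} if
$|B\cap\pi|\ge\max\{|B|,1/p\}/\lambda$. A pair that is not tight satisfies
$1+p|B|\ge\lambda p|B\cap\pi|$. So if these pairs have weight at least $\Gamma q^d/2$, the cost is
at least $\lambda N/2$.

Otherwise, the tight pairs have weight at least $\Gamma q^d/2$. Fix $B$, and suppose that
$(\pi,B)$ is tight for some pattern $\pi$ with star set $S$. Pick two independent uniform points
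of $B$. Both lie in $\pi$ with probability at least $\lambda^{-2}$. The number of points at
distance less than $h$ from a given point is at most
\[
(dq)^h\le q^{s/2}\le q^s/(2\lambda)\le|B\cap\pi|/2 .
\]
Hence, with probability at least $1/(2\lambda^2)$, the two points differ in at least $h$
coordinates and all of these lie in $S$. On the other hand, a fixed set of at least $h$
coordinates lies in at most a $2^{-h}$ fraction of all star sets. By averaging, at most a
$2\lambda^22^{-h}=2/\lambda$ fraction of the star sets occur in a tight pair with $B$.

Patterns with the same star set are disjoint. So the tight pairs of $B$ have total weight at most
$2\Gamma|B|/\lambda$. Summing over $B$ gives $\sum_B|B|\ge\lambda q^d/4$, and the cost is at least
$\lambda N/4$. In both cases it is $\Omega(N\cdot2^{s/12})$.
\end{proof}

\appendix
\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:induced}]
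Give each vertex $v$ of $H$ a new partner $v^*$. For a pair $(A,B)$, let $G$ consist of $H$ and
the edges $vv^*$ for all $v\notin A\cup B$. This graph is bipartite and has $4n_0$ vertices. Let
$k$ be the number of vertices of $H$ outside $A\cup B$. Every edge of $G$ that is not in $H[A,B]$
touches one of these $k$ vertices, and each of them can be matched to its partner. Hence
$\mu(G)=k+\mu(H[A,B])\le2n_0$. Moreover, any matching $M$ of $G$ has at least $|M|-k$ edges in
$H[A,B]$. So if $\E|M|\ge(1-\eps_0)\mu(G)$, its restriction to $H[A,B]$ has the required expected
size.

With a fully dynamic algorithm, we insert the edges of $H$ once. For each pair, we make at most
$2n_0$ updates to the partner edges and request a report. This sequence does not depend on the
answers, so it can be given to the algorithm in advance.

With an incremental algorithm, we also insert $H$ once. For each pair, we insert the required
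partner edges, request a report, and then undo these operations using a log of the memory
changes. With a decremental algorithm, we preprocess $H$ with all partner edges present. For each
pair, we delete the partner edges of $A\cup B$, request a report, and undo. In both cases each
report is produced by a fixed, valid sequence of operations, and undoing costs no more than
doing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shearer}]
Let $Y$ be the set of kept coordinates. By convexity of relative entropy,
$\KL(\zeta^\rho\|\xi)\le\E_Y\KL(\zeta_Y\|\xi_Y)$, where the subscript denotes the marginal on $Y$.
For $\omega\sim\zeta$, let $k_i$ be the expected relative entropy, with respect to $\xi_i$, of the
law of $\omega_i$ given all earlier coordinates. The chain rule gives
$\KL(\zeta\|\xi)=\sum_ik_i$. Conditioning only on the earlier coordinates in $Y$ cannot increase
this expectation, again by convexity. Thus $\KL(\zeta_Y\|\xi_Y)\le\sum_{i\in Y}k_i$, and we take
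the expectation over $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
By Hoeffding's inequality, a uniform $c\in\{\pm1\}^{16g}$ satisfies $|\ip{c}{c'}|>8g$ with
probability at most $2\exp(-2g)$, for any fixed $c'\in\{\pm1\}^{16g}$. Since
$2^g\cdot2\exp(-2g)<1$, we can choose the $2^g$ vectors greedily by exhaustive search.
\end{proof}

\end{document}
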